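\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\out}{\mathrm{out}}

\begin{document}

\title[Uniform embeddings without coarse embeddings.]{Uniform embeddings without coarse embeddings between uniformly convex spaces.}
\author{Claude}
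\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct separable uniformly convex Banach spaces $X$ and $Y$ such that $X$ uniformly embeds into $Y$, but $X$ does not coarsely embed into $Y$. Hence uniform and coarse embeddability are different relations already on the separable superreflexive spaces. The obstruction is local: $X$ does not coarsely embed into any Banach space which is finitely representable in $Y$.
\end{abstract}

\maketitle

\section{Introduction.}

Uniform embeddings record the small scale geometry of a metric space, and coarse embeddings record its large scale geometry. For a map $g$ between metric spaces and $t\geq 0$, put
$$\omega_g(t)=\sup_{d(x,y)\leq t}d(g(x),g(y))\quad\text{and}\quad\rho_g(t)=\inf_{d(x,y)\geq t}d(g(x),g(y)).$$
Then $g$ is a \emph{uniform embedding} when $\omega_g(t)\to0$ as $t\to 0$ and $\rho_g$ is positive on $(0,\infty)$. It is a \emph{coarse embedding} when $\omega_g$ is finite everywhere and $\rho_g(t)\to\infty$ as $t\to\infty$. For general metric spaces the two notions are unrelated. In a Banach space, however, dilations exchange the small and the large scales, and this leads to one of the basic questions of the nonlinear theory.

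\begin{problem}\label{prob}
Among Banach spaces, is uniform embeddability the same relation as coarse embeddability?
\end{problem}

This question motivates B. M. Braga's paper \cite{Br}. It is Problem 1 in the book of F. Baudier and G. Lancien \cite{BL}, and both of its implications are listed as open in \cite{Da}. The answer is positive when the target is a Hilbert space (N. Randrianarivony \cite{Ra}) or $\ell_\infty$ (N. Kalton \cite{Ka2}). Examples of Kalton \cite{Ka3} and A. Naor \cite{N} cast doubt on the passage from coarse to uniform embeddings. The opposite passage has a good deal of evidence in its favor. Suppose that $X$ uniformly embeds into $Y$. C. Rosendal proved that $X$ coarsely embeds into $\ell_p(Y)$, for $1\leq p<\infty$ (see \cite{Ro1}). Braga proved that $X$ coarsely embeds into $Y$ itself if $Y$ is minimal (see \cite{Br}, Theorem 1.2(i)). Rosendal later showed that it suffices for $Y$ to contain an isomorphic copy of $Y\oplus Y$ (see \cite{Ro2}, Theorem 3).

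We show that this implication is false, even for separable superreflexive spaces.

\begin{theorem}\label{main}
There exist separable uniformly convex Banach spaces $X$ and $Y$ with the following properties.
\begin{enumerate}[(i)]
\item $X$ uniformly embeds into $Y$.
\item $X$ does not coarsely embed into any Banach space which is finitely representable in $Y$. In particular, $X$ does not coarsely embed into $Y$.
\end{enumerate}
\end{theorem}

So the assumptions on the target in the theorems of Braga and Rosendal cannot be removed, not even if one is allowed to replace $Y$ by an ultrapower. Moreover, the failure is witnessed by a very small part of $X$. Recall that a metric space is \emph{locally finite} if its bounded subsets are finite.

\begin{cor}\label{locfin}
For the spaces of Theorem \ref{main}, some locally finite subset of $X$ does not coarsely embed into $Y$.
\end{cor}

The theorems of Braga and Rosendal are proved by adding up rescaled copies of the given embedding, and the assumptions on the target keep the copies from cancelling each other. Our task is to build a target in which cancellation cannot be avoided, whatever map one tries. The paper is organized as follows.

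Section \ref{background} collects the tools we use. In Section \ref{secmodel}, we solve an easier problem, in which the target carries many norms. We find a map $\varphi:E\to G$ between finite dimensional spaces, and a finite family of norms on $G$, such that $\varphi$ is a uniform embedding for each of the norms, while no single map is a good coarse embedding for all of them (Proposition \ref{model}).

In Section \ref{secrandom}, we use these data to define finite dimensional spaces $X_n$ and $Y_n$. The space $Y_n$ has many $G$-valued coordinates, and the norms of the family are assigned to these coordinates at random. An extra term in the norm of $Y_n$ leaves its bounded sets with too little entropy to encode the assignment. In Section \ref{secrigid}, we prove that, as a result, any coarse map $X_n\to Y_n$ yields one map into $G$ which has essentially the same moduli for all the norms of the family at once (Theorem \ref{rigid}). In Section \ref{secproof}, we sum a sequence of such spaces and prove Theorem \ref{main} and Corollary \ref{locfin}.

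Several ingredients have classical sources. Summing finite dimensional spaces with decreasing exponents and rapidly growing dimensions is the scheme of T. Figiel's space which is not isomorphic to its square \cite{F}. Playing entropy against probability to produce spaces with few operators goes back to E. Gluskin \cite{Gl}. Lemma \ref{cotype} and its use in Section \ref{secrigid} are a Gaussian variant of the smoothing argument of M. Mendel and A. Naor for metric cotype \cite{MN}. Step 3 of Section \ref{secrigid} is related to T. Austin's theorem that $\ell_\infty$-Lipschitz functions essentially depend on few coordinates \cite{Au}. Ramsey's theorem is applied to graphs of finite sets as in \cite{Ka1} and \cite{BLS}.

\section{Background and notation.}\label{background}

\subsection{Banach space theory.}

Banach spaces are real unless stated otherwise, and $U\oplus V$ carries the maximum norm. Hilbertian norms are written $|\cdot|$, a \emph{Euclidean space} is a finite dimensional Hilbert space, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. We denote the cardinality of $A$ by $\#A$. We write $a\lesssim b$ if $a\leq Cb$ for an absolute constant $C$. All our exponents $q$ are at most $1001$, so constants which depend only on $q$ count as absolute.

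A space $U$ is \emph{finitely representable} in $Y$ if its finite dimensional subspaces embed linearly into $Y$ with distortions arbitrarily close to $1$. Equivalently, $U$ is isometric to a subspace of an ultrapower $Y^\cU$.

Let $T(V)\in[0,\infty]$ be the type $4/3$ constant of $V^*$, that is, the least $T$ for which
$$\Ex\Big\|\sum_i\eps_iv_i^*\Big\|^{4/3}\leq T^{4/3}\sum_i\|v_i^*\|^{4/3}$$
holds for all finite sequences in $V^*$, the $\eps_i$ being independent random signs. It is finite if $\dim V<\infty$, and $T(U\oplus V)\leq T(U)+T(V)$. Clarkson's inequality
\begin{equation}\label{clarkson}
\|x+y\|^4+\|x-y\|^4\leq 8(\|x\|^4+\|y\|^4)
\end{equation}
holds in Hilbert spaces and passes to subspaces and $\ell_4$-sums. The spaces $V$ which satisfy it have a common modulus of uniform convexity. They also have $T(V)\leq1$: by duality, $\|x^*+y^*\|^{4/3}+\|x^*-y^*\|^{4/3}\leq2(\|x^*\|^{4/3}+\|y^*\|^{4/3})$ in $V^*$, and one can iterate this.

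\subsection{Modular sums.}

For $q\geq2$, let $\cO_q$ be the set of increasing bijections $\Theta$ of $[0,\infty)$ such that $\Theta(t^{1/2})$ is convex and $\Theta(t^{1/q})$ is concave. Then $\cO_r\subset\cO_q$ for $r\leq q$. Each $\Theta\in\cO_q$ is convex and satisfies
\begin{equation}\label{growth}
\lambda^2\Theta(t)\leq\Theta(\lambda t)\leq\lambda^q\Theta(t),\quad\text{for }\lambda\geq1.
\end{equation}
If $\theta(t)=\min\{at^p,bt^q\}$, with $a,b>0$ and $2\leq p\leq q$, we set $\widehat\theta(t)=\int_0^t\theta(\tau)\,d\tau/\tau$. Since $\theta(t)/t^2$ is nondecreasing and $\theta(t)/t^q$ is nonincreasing, we have $\widehat\theta\in\cO_q$ and $\theta/q\leq\widehat\theta\leq\theta/2$.

Given countably many Banach spaces $V_b$ and functions $\Theta_b\in\cO_q$, the \emph{modular sum} of the $V_b$ consists of the sequences $y=(y_b)_b$ whose \emph{modular} $\fm(y)=\sum_b\Theta_b(\|y_b\|)$ is finite. Its norm is $\|y\|=\inf\{\lambda>0\mid\fm(y/\lambda)\leq1\}$. Coordinate projections are contractive, finitely supported vectors are dense, and \eqref{growth} gives
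\begin{equation}\label{modnorm}
\min\{\|y\|^2,\|y\|^q\}\leq\fm(y)\leq\max\{\|y\|^2,\|y\|^q\}.
\end{equation}

\begin{lemma}\label{uc}
If all the $V_b$ satisfy \eqref{clarkson}, then their modular sum is uniformly convex.
\end{lemma}

\begin{proof}
By the definition of $\cO_q$, the modular sum of one dimensional spaces is a $2$-convex and $q$-concave lattice, with both constants equal to $1$. Such a lattice is uniformly convex (see \cite{LT}, Theorem 1.f.1). By a theorem of M. Day \cite{Day}, the sum, over a uniformly convex lattice of sequences, of spaces with a common modulus of convexity is uniformly convex.
\end{proof}

\subsection{Interpolation with a Hilbert space.}

The next lemma is standard (see \cite{P1} and \cite{BeL}).

\begin{lemma}\label{interp}
Let $\|\cdot\|_0\geq\|\cdot\|_1$ be norms on a finite dimensional complex vector space, with $\|\cdot\|_1$ Hilbertian, and let $\|\cdot\|_{1/2}$ be the complex interpolation norm of parameter $1/2$. Then $\|\cdot\|_{1/2}\leq\|\cdot\|_0$, and $\|\cdot\|_{1/2}$ satisfies \eqref{clarkson}. If $\|y\|_{1/2}\leq1$ and $\lambda>0$, then $y=y_0+y_1$ with $\|y_0\|_0\leq\lambda$ and $\|y_1\|_1\leq1/\lambda$.
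\end{lemma}

\begin{proof}
The first assertion is clear. The map $(x,y)\mapsto(x+y,x-y)$ has norm $2$ on $\ell_\infty^2(\|\cdot\|_0)$ and norm $\sqrt2$ on $\ell_2^2(\|\cdot\|_1)$. So its norm on $\ell_4^2(\|\cdot\|_{1/2})$ is at most $2^{3/4}$, which is \eqref{clarkson}. Finally, take a bounded analytic function $F$ on the strip with $F(1/2)=y$ and with boundary norms at most $2$. Write $y$ as the Poisson integral of $\lambda^{1-2z}F(z)$, and let $y_0$ and $y_1$ be the contributions of the two boundary lines, each of which has harmonic measure $1/2$.
\end{proof}

\subsection{Probabilistic tools.}

We use McDiarmid's inequality \cite{Mc}: if $F$ is a function of $N$ independent random variables, and changing one of them changes $F$ by at most $c$, then $\Pb(F-\Ex F\geq t)\leq\exp(-2t^2/(Nc^2))$.

Let $\gamma$ and $\gamma'$ be independent standard Gaussian vectors in a Euclidean space $H$. For $0<\sigma<1$, put $\mathcal P_\sigma F(x)=\Ex F(\sqrt{1-\sigma^2}\,x+\sigma\gamma)$. This operator multiplies the Hermite polynomials of degree $k$ by $(1-\sigma^2)^{k/2}$. Hence, for Lipschitz $F:H\to\R$,
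\begin{equation}\label{hermite}
\Ex|F(\gamma)-\mathcal P_\sigma F(\gamma)|^2\leq\sigma^2\,\Ex|\nabla F(\gamma)|^2.
\end{equation}
For Lipschitz functions $h_1$ and $h_2$, we also have the covariance identity (see \cite{BGH})
\begin{equation}\label{cov}
\mathrm{Cov}(h_1(\gamma),h_2(\gamma))=\int_0^1\Ex\big\langle\nabla h_1(\gamma),\nabla h_2(t\gamma+\sqrt{1-t^2}\,\gamma')\big\rangle\,dt.
\end{equation}

\begin{lemma}\label{conc}
Let $\|\cdot\|$ be any norm on $H$. Suppose that $F_1:H\to\R$ is $1$-Lipschitz for $\|\cdot\|$, that $F_2$ is $C^1$ with bounded gradient, and that $|F_1-F_2|\leq5$. Then
$$\Pb(|F_1(\gamma)-F_1(\gamma')|>24)\leq8\,\Ex\|\nabla F_2(\gamma)\|.$$
\end{lemma}

\begin{proof}
We may assume that $0$ is a median of $F_1(\gamma)$. Let $h_1=\min\{1,(F_1-11)_+\}$ and $h_2=\min\{1,(6-F_2)_+\}$. Then $h_1h_2=0$, and $h_2=1$ wherever $F_1\leq0$. As $|\langle\nabla h_1,v\rangle|\leq\|v\|$ for all $v$, identity \eqref{cov} gives
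$$\tfrac12\Pb(F_1(\gamma)\geq12)\leq\Ex h_1(\gamma)\,\Ex h_2(\gamma)=|\mathrm{Cov}(h_1(\gamma),h_2(\gamma))|\leq\Ex\|\nabla F_2(\gamma)\|.$$
The same bound holds for the event $F_1(\gamma)\leq-12$, and the lemma follows.
\end{proof}

\section{Norms with no common coarse embedding.}\label{secmodel}

Let $q\in[1000,1001]$. A \emph{$q$-model} is a tuple $(E,G,M,\cL,\varphi)$ of the following kind.
\begin{enumerate}[(a)]
\item $E=\R^d$ and $G$ are Euclidean spaces.
\item $M\in\cO_q$, $M(1)=1$, and $M(t)/t^q$ is bounded.
\item $\cL$ is a finite nonempty set of functions on $G$, called \emph{labels}. Each label has the form $\Phi(y)=\sum_i\Theta_i(|y_i|)$, where the $y_i$ are the components of $y$ in an orthogonal decomposition of $G$ which may depend on $\Phi$. Here $\Theta_i\in\cO_q$ and $\Theta_i(t)/t^q$ is bounded.
\item $\varphi:E\to G$ has the form $\varphi(u)=\Gamma u+\sum_\xi\exp(\ii\langle\xi,u\rangle)w_\xi$. Here $\Gamma$ is linear, $\xi$ runs over a finite subset of $E$, and the $w_\xi$ lie in the complexification $G_{\mathbb C}$.
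\end{enumerate}
A label $\Phi$ is a modular on $G$, and we denote its norm by $\|\cdot\|_\Phi$.

\begin{prop}\label{model}
For each $q\in[1000,1001]$ and each integer $R$ larger than an absolute constant, there are a $q$-model $(E,G,M,\cL,\varphi)$ and a finite set $K\subset E$ with the following properties.
\begin{enumerate}[(i)]
\item For all $\Phi\in\cL$ and $u,v\in E$,
$$\min\{1,M(|u-v|)\}\lesssim\Phi(\varphi(u)-\varphi(v))\lesssim M(|u-v|).$$
\item Let $C\geq1$, and let $\rho:[0,\infty)\to[0,\infty)$ be nondecreasing and unbounded. If $R$ exceeds a number depending only on $C$ and $\rho$, then no map $\mu:K\to G$ satisfies
\begin{equation}\label{common}
\rho(|u-v|)-C\leq\|\mu(u)-\mu(v)\|_\Phi\leq C|u-v|+C
\end{equation}
for all $u,v\in K$ and all $\Phi\in\cL$.
\end{enumerate}
\end{prop}

The increments of $\varphi$ will be close to functions with values in $\{-1,0,1\}$. This leaves us free to shrink, with some label, any vector which is far from the multiples of such functions. The large increments of a map $\mu$ as in (ii) must then be close to such multiples, and we will see that the multipliers cannot grow.

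\subsection{The construction.}

By Ramsey's theorem, choose $d$ with the following property. If, for each $k\leq R$, the subsets of $\{1,\ldots,d\}$ of size $R+k$ are colored with $R^6$ colors, then some set of size $3R$ is homogeneous for all these colorings. Let $E=\R^d$, and let $K$ consist of the indicator vectors $1_B$ of the subsets $B\subset\{1,\ldots,d\}$ of size $R$.

Put $R'=R^{q/4-1}$, so $R'\geq R^2$. Choose $\xi_1,\ldots,\xi_p\in E$ such that
\begin{align}
\frac1p\sum_i\langle\xi_i,u\rangle^2&\leq2|u|^2,&&\text{for all }u\in E,\label{xi1}\\
\frac1p\sum_i\mathrm{dist}(\langle\xi_i,u\rangle,\Z)&\gtrsim\min\{1,|u|\},&&\text{for }1/R\leq|u|\leq R'.\label{xi2}
\end{align}
A large sample of standard Gaussian vectors will do. Indeed, both inequalities hold in expectation, the first one with constant $1$. Since \eqref{xi1} makes the left side of \eqref{xi2} a $\sqrt2$-Lipschitz function of $u$, it is enough to apply the law of large numbers to the covariance matrix and to the points of a fine finite net.

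Give $\Omega=\{1,\ldots,p\}\times\R/\Z$ its uniform probability measure. An element of $L_2(\Omega)$ with values in $\{-1,0,1\}$ is called a \emph{sign function}; its norm is at most $1$. Let $\chi(u)\in L_2(\Omega)$ be the indicator of the set of all $(i,\tau)$ with $\tau-\langle\xi_i,u\rangle\in[0,1/2)$ modulo $1$. Then $\chi(u)-\chi(v)$ is a sign function, and
\begin{equation}\label{chi}
|\chi(u)-\chi(v)|^2=\frac2p\sum_i\mathrm{dist}(\langle\xi_i,u-v\rangle,\Z).
\end{equation}
Let $G_0\subset L_2(\Omega)$ consist of the functions which are trigonometric polynomials of degree at most $R$ in $\tau$. Let $\varphi_0(u)$ be the orthogonal projection of $\chi(u)$ onto $G_0$. For $\nu\neq0$, the $\nu$-th Fourier coefficient of $1_{[0,1/2)}$ has modulus at most $1/(\pi|\nu|)$. Together with \eqref{xi1} and \eqref{chi}, this gives
\begin{equation}\label{phi0}
|\varphi_0(u)-\chi(u)|^2\leq\frac1R\quad\text{and}\quad|\varphi_0(u)-\varphi_0(v)|^2\leq\min\{3|u-v|,16R|u-v|^2\}.
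\end{equation}
Let $G$ be the orthogonal sum of $G_0$ and $E$, and let $\varphi(u)=(\varphi_0(u),u)$. This map has the form required in (d). Define
$$\theta_M(t)=\min\{t^{q/2},R^{q/2}t^q\}\quad\text{and}\quad\theta_\Psi(t)=\min\{(t/R')^2,R^{q/2}t^q\}.$$
In both minima the two terms cross at $t=1/R$, and $\theta_\Psi\leq\theta_M$. Let $M=\widehat\theta_M/\widehat\theta_M(1)$ and $\Psi=\widehat\theta_\Psi$. Up to absolute constants, $M$ is $\theta_M$ and $\Psi$ is $\theta_\Psi$.

Let $0\neq m\in G_0$. We call $a>0$ a \emph{height} of $m$ if $|m-ah|\leq|m|/100$ for some sign function $h$. We call $m$ \emph{deep} if it has a height $a\leq|m|^{q/(q-2)}$, and \emph{shallow} otherwise. Every height of $m$ is at least $0.99|m|$, so all sufficiently small nonzero vectors are shallow. Fix a finite set $\mathcal S$ of shallow vectors such that every shallow vector of norm at most $R^2$ is within distance $1$ of $\mathcal S$.

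For $m\in\mathcal S$, let $\theta_m(t)=\min\{(t/|m|)^2,t^q\}$ and $m_0=m/|m|$. For $(y,u)\in G$, define
\begin{align*}
\Phi_m(y,u)&=|y-\langle y,m_0\rangle m_0|^q+\widehat\theta_m(|\langle y,m_0\rangle|)+\Psi(|u|),\\
\Phi_*(y,u)&=|y|^q+M(|u|).
\end{align*}
Let $\cL=\{\Phi_*\}\cup\{\Phi_m\mid m\in\mathcal S\}$. This completes the definition of the $q$-model. Notice that $\Phi_m(y,0)\leq|y|^q$, and that
\begin{equation}\label{labels}
\|(y,0)\|_{\Phi_m}\leq|y|,\qquad\|(m,0)\|_{\Phi_m}\leq1,\qquad\|(0,u)\|_{\Phi_m}\leq|u|/R'.
\end{equation}

\subsection{The two properties.}

\begin{proof}[Proof of Proposition \ref{model}(i)]
Put $t=|u-v|$, $y=\varphi_0(u)-\varphi_0(v)$ and $h=\chi(u)-\chi(v)$. By \eqref{phi0}, $|y|^q\lesssim M(t)$. As $\Psi\lesssim M$, the upper estimate follows.

The lower estimate is trivial for $\Phi_*$, so consider $\Phi_m$. Let $C_0$ be a large absolute constant, and assume $R\geq C_0$. If $t\leq C_0/R$, then $\Psi(t)\gtrsim M(t)$. If $t\geq R'$, then $\Psi(t)\gtrsim1$. So we may assume that $C_0/R\leq t\leq R'$. By \eqref{xi2}, \eqref{chi} and \eqref{phi0}, if $C_0$ is large enough, then
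$$|y-h|\leq|y|/1000\quad\text{and}\quad|y|^q\gtrsim\min\{1,t\}^{q/2}\gtrsim\min\{1,M(t)\}.$$
It therefore suffices to show that $\Phi_m(y,0)\gtrsim|y|^q$. Let $\lambda=\langle y,m_0\rangle$. If $|y-\lambda m_0|\geq|y|/1000$, there is nothing to prove. Otherwise $|\lambda|\geq|y|/2$ and $|\lambda m_0-h|\leq|y|/500\leq|\lambda|/100$. Multiplying by $|m|/|\lambda|$, we see that $|m|/|\lambda|$ is a height of $m$. As $m$ is shallow, $|m|/|\lambda|>|m|^{q/(q-2)}$, that is, $|\lambda|^q<(\lambda/|m|)^2$. Hence $\widehat\theta_m(|\lambda|)\gtrsim|\lambda|^q\gtrsim|y|^q$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}(ii)]
Suppose that $\mu=(\mu_0,\mu_1):K\to G_0\times E$ satisfies \eqref{common}. We have $\|(y,u)\|_{\Phi_*}\geq\max\{|y|,|u|\}$, and distinct points of $K$ are at distance at least $\sqrt2$. So $\mu_0$ and $\mu_1$ are $L$-Lipschitz, with $L=2C$. Choose $k_0$ such that
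$$\rho(\sqrt{2k_0})\geq C+1+100(2L+1).$$
We may assume that $R\geq k_0$ and $L\sqrt{2R}\leq R^2$. Then all increments of $\mu_0$ and $\mu_1$ have norm at most $R^2$.

Write $y(B,B')=\mu_0(1_B)-\mu_0(1_{B'})$. Say that $(B,B')$ has \emph{pattern $k$} if $\#(B\setminus B')=k$ and $B\cap B'<B\setminus B'<B'\setminus B$, where $I<I'$ means that all elements of $I$ precede all elements of $I'$. Such a pair is determined by the set $B\cup B'$, which has size $R+k$, and $|1_B-1_{B'}|=\sqrt{2k}$.

Let $(B,B')$ have pattern $k\geq k_0$, and let $y=y(B,B')$. By \eqref{common} and \eqref{labels},
\begin{equation}\label{large}
|y|\geq\rho(\sqrt{2k})-C-1\geq100(2L+1).
\end{equation}
If $y$ were shallow, we could pick $m\in\mathcal S$ with $|y-m|\leq1$, and \eqref{labels} would give $\|\mu(1_B)-\mu(1_{B'})\|_{\Phi_m}\leq3$, contrary to \eqref{common}. So $y$ is deep, and it has a height $a\leq|y|^2\leq R^4$. Choose one, and color $B\cup B'$ by $(\lceil|y|\rceil,\lceil a\rceil)$.

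Pass to a homogeneous set, which we identify with $\{1,\ldots,3R\}$. For $k_0\leq k\leq R$, let $(D_k,a_k)$ be the color of its pairs of pattern $k$. For each such pair there is a sign function $h$ with
\begin{equation}\label{flat}
|y(B,B')-a_kh|\leq D_k/50\quad\text{and}\quad a_k|h|\geq0.97D_k.
\end{equation}
In particular, $D_k\leq2a_k$. We also have $a_k\leq D_k^2$ and $D_k\geq100(2L+1)$. We will use the following inequality, which holds pointwise on $\Omega$: if $h$ is a sign function, $h'$ is integer valued and $a'\geq2a>0$, then
\begin{equation}\label{gap}
|ah-a'h'|\geq a|h|.
\end{equation}
Consider the sets $B=\{1,\ldots,R\}$,
\begin{align*}
B_k&=\{1,\ldots,R-k\}\cup\{R+1,\ldots,R+k\},\\
B'_l&=\{1,\ldots,R-l\}\cup\{2R+1,\ldots,2R+l\}.
\end{align*}

\medskip\noindent\textbf{Claim 1:} If $k_0\leq k<R$, then $a_{k+1}<2a_k$.\medskip

The pairs $(B,B_k)$ and $(B,B_{k+1})$ have patterns $k$ and $k+1$. As $|1_{B_k}-1_{B_{k+1}}|=\sqrt2$, the vectors $y(B,B_k)$ and $y(B,B_{k+1})$ are within $2L$ of each other. So $D_{k+1}\leq1.01D_k$. If $a_{k+1}\geq2a_k$, then \eqref{flat} and \eqref{gap} give $0.97D_k\leq(D_k+D_{k+1})/50+2L\leq0.06D_k$, which is absurd.

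\medskip\noindent\textbf{Claim 2:} If $k_0\leq k<l\leq R$ and $a_l\geq2a_k$, then $D_l\geq8D_k$.\medskip

Both $(B,B'_l)$ and $(B_k,B'_l)$ have pattern $l$, and $y(B,B_k)=y(B,B'_l)-y(B_k,B'_l)$. So $y(B,B_k)$ is within $2D_l/50$ of $a_lh'$, for an integer valued $h'$. By \eqref{flat} and \eqref{gap}, $0.97D_k\leq D_k/50+2D_l/50$, and the claim follows.\medskip

Starting from $k_0$, let $k_{i+1}$ be the least $l\in(k_i,R]$ with $a_l\geq2a_{k_i}$, as long as there is one. Let $k_J$ be the last index obtained. By Claim 1, $a_{k_{i+1}}<4a_{k_i}$. By Claim 2, the ratio $D_{k_i}/a_{k_i}$ therefore at least doubles at each step. It is at least $1/D_{k_0}$ at the start, and it never exceeds $2$. Thus $2^J\leq2D_{k_0}$, and
$$D_R\leq2a_R\leq4a_{k_J}\leq4^{J+1}a_{k_0}\leq16D_{k_0}^4\leq16(L\sqrt{2k_0}+1)^4.$$
The right side depends only on $C$ and $\rho$. By \eqref{large}, $D_R\geq\rho(\sqrt{2R})-C-1$, which is a contradiction for large $R$.
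\end{proof}

\section{Random finite dimensional spaces.}\label{secrandom}

Throughout this section and the next one, we fix a $q$-model $(E,G,M,\cL,\varphi)$ with $q>1000$, a finite set $K\subset E$, and numbers $r\in[1000,q)$ and $T\geq1$. The integer $n$ is assumed to be large in terms of these data. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $n\to\infty$, and \emph{the implied bounds depend on these data only}. We put $N=n^{25}$, so that
$$N^{1/q}\leq N^{1/r}\leq n^{1/40}.$$

\subsection{Sites.}

Fix a set $S\subset\{-n^{-1/2},n^{-1/2}\}^n$ of $N$ unit vectors, called \emph{sites}, such that $|\langle s,t\rangle|\leq n^{-1/3}$ for distinct $s,t\in S$. Independent random vectors have this property with high probability, since each pair fails with probability at most $2\exp(-n^{1/3}/2)$. Let $\kappa=\lfloor n^{1/3}\rfloor$. The Gram matrix of at most $\kappa$ sites has norm at most $2$.

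\begin{lemma}\label{frame}
Let $P$ be a linear map from $\R^n$ into a Hilbert space.
\begin{enumerate}[(i)]
\item If $\|P\|_\HS\leq n^{1/20}$, then $|Pt|>n^{-1/20}$ for at most $n^{1/4}$ sites $t$.
\item If $1000\leq p\leq1001$, then $\sum_{t\in S}|Pt|^p\leq(2\|P\|_\HS)^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $I\subset S$ and $\#I\leq\kappa$, then $\sum_{t\in I}|Pt|^2\leq2\|P\|_\HS^2$. This gives (i). In (ii), the $\kappa$ largest terms add up to at most $(2\|P\|_\HS^2)^{p/2}$. Each of the others is at most $(2\|P\|_\HS^2/\kappa)^{p/2}$, and $N\leq\kappa^{p/2}$.
\end{proof}

For $x=(x(1),\ldots,x(n))\in E^n$, $w\in\R^n$ and $u\in E$, write
$$x_w=\sum_{a=1}^nw(a)x(a)\in E\quad\text{and}\quad w\otimes u=(w(1)u,\ldots,w(n)u)\in E^n.$$
Thus $(s\otimes u)_t=\langle s,t\rangle u$ and $\langle x,s\otimes u\rangle=\langle x_s,u\rangle$. Define $\phi:E^n\to G^S$ by $\phi(x)=(\varphi(x_s))_{s\in S}$.

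\subsection{A norm with small entropy.}

\begin{lemma}\label{Z}
There are a norm $\|\cdot\|_Z$ on $G^S$ which satisfies \eqref{clarkson}, and a set $\cN\subset G^S$ with $\#\cN\leq\exp(n^{18})$, such that
\begin{enumerate}[(i)]
\item $\|\phi(x)-\phi(x')\|_Z\leq n^{-1/2}|x-x'|$, for all $x,x'\in E^n$, and
\item if $\|y\|_Z\leq n$, then $\sum_{s\in S}|y_s-y'_s|^2\leq Nn^{-4}$ for some $y'\in\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $G_{\mathbb C}^S$, let $\|y\|_1=(N^{-1}\sum_s|y_s|^2)^{1/2}$, and consider
$$\cV=\big\{(\exp(\ii\langle z,s\rangle)w)_{s\in S}\ \big|\ z\in\R^n,\ w\in G_{\mathbb C},\ |w|\leq1\big\}.$$
One may restrict $z$ to $[0,2\pi\sqrt n]^n$. So $\cV$ is compact, and it has a $(9n^8)^{-1}$-net for $\|\cdot\|_1$ with $\exp(O(n\log n))$ elements. The set $\cV$ is balanced, and it spans $G_{\mathbb C}^S$ because distinct characters of $\R^n$ are linearly independent. Let $\|\cdot\|_0$ be the norm whose unit ball is the convex hull of $\cV$. Then $\|\cdot\|_1\leq\|\cdot\|_0$. With the notation of Lemma \ref{interp}, let $\|y\|_Z=n^{-1}\|y\|_{1/2}$ for $y\in G^S$.

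(i) Let $e\in E$ be a unit vector. The derivative of $\varphi(x_s)$ with respect to $x(a)$, in the direction $e$, is
$$s(a)\Big(\Gamma e+\sum_\xi\ii\langle\xi,e\rangle\exp(\ii\langle\xi,x_s\rangle)w_\xi\Big).$$
Here $\langle\xi,x_s\rangle$ is linear in $s$, and $s(a)=-\ii n^{-1/2}\exp(\ii\frac\pi2\sqrt n\,s(a))$. So, as a function of $s$, this derivative has $\|\cdot\|_0$-norm $O(n^{-1/2})$. Therefore
$$\|\phi(x)-\phi(x')\|_0=O\Big(n^{-1/2}\sum_a|x(a)-x'(a)|\Big)=O(|x-x'|),$$
and (i) follows.

(ii) We have $\|y\|_{1/2}\leq n^2$. By Lemma \ref{interp} with $\lambda=3n^4$, we can write $y=3n^6y_0+y_1$, where $y_0$ is in the convex hull of $\cV$ and $\|y_1\|_1\leq n^{-2}/3$. We now use B. Maurey's empirical method (see \cite{P2}). The vector $y_0$ is the mean of a $\cV$-valued random vector, and the average of $k=81n^{16}$ independent copies of this vector has expected squared $\|\cdot\|_1$-distance at most $1/k$ from $y_0$. So $y_0$ is within $(9n^8)^{-1}$ of an average of $k$ elements of $\cV$. Replacing these by elements of the net, we find that $y$ is within $n^{-2}$ of $3n^6$ times an average of $k$ elements of the net. There are $\exp(O(n^{17}\log n))$ such vectors, and we let $\cN$ consist of their real parts.
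\end{proof}

\subsection{Assigning the labels.}

From $\cN$ we build a family of graphs and a family of sets. The labels will be chosen so as to look random to all their members.

Given $y^1,\ldots,y^n\in\cN$, define $P_s:\R^n\to G$ by $P_sw=\sum_aw(a)y^a_s$. Draw an arrow $s\to t$ between distinct sites when
$$\|P_s\|_\HS\leq n^{1/20}\quad\text{and}\quad|P_st|>n^{-1/20}.$$
Let $\mathfrak D$ be the family of directed graphs obtained in this way. Then $\#\mathfrak D\leq\exp(n^{19})$. By Lemma \ref{frame}(i), all out-degrees are at most $n^{1/4}$.

Let $Q=[-1/d,1/d]^d$, a cube contained in the unit ball of $E$. Given $z^1,\ldots,z^n\in E^n$, $s\in S$ and $u\in K$, let
\begin{equation}\label{index}
i(s,u)=\min\{i\mid z^i_s\in u+Q\},
\end{equation}
with $i(s,u)=1$ if there is no such $i$. Let $\mathfrak Y\subset G^S$ consist of all vectors $(y^{i(s,u)}_s)_{s\in S}$, as $u\in K$, $z^1,\ldots,z^n\in E^n$ and $y^1,\ldots,y^n\in\cN$ vary. For fixed $u$, the set $\{s\mid z_s\in u+Q\}$ is determined by which of $2dN$ closed half-spaces of $E^n$ contain $z$. As $\dim E^n=dn$, there are at most $(2dN+1)^{dn}$ possibilities for it. Hence
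$$\#\mathfrak Y\leq\#K\cdot(2dN+1)^{dn^2}\exp(n^{19}).$$
Let $\mathfrak B$ be the family of all sets
$$\{s\in S\mid\|y_s-y'_s\|_\Phi\notin I\},$$
where $y,y'\in\mathfrak Y$, $\Phi\in\cL$, and $I\subset\R$ is an interval, possibly empty. For given $y$, $y'$ and $\Phi$, there are at most $(N+1)^2$ such sets. So $\#\mathfrak B\leq\exp(n^{20})$. Also, $S\in\mathfrak B$.

\begin{lemma}\label{random}
There are a set $A\subset S$ and labels $\Phi_s\in\cL$, for $s\in A$, such that
\begin{enumerate}[(i)]
\item for all $B\in\mathfrak B$ and $\Phi\in\cL$,
$$\big|\#\{s\in B\cap A\mid\Phi_s=\Phi\}-\#B/n\big|\leq Nn^{-3/2},$$
\item in each graph of $\mathfrak D$, at most $Nn^{-3/2}$ elements of $A$ receive an arrow from $A$.
\end{enumerate}
In particular, $N/(2n)\leq\#A=O(N/n)$.
\end{lemma}

\begin{proof}
Independently for each site $s$, let $s$ receive each given label with probability $1/n$, and no label with the remaining probability. Let $A$ be the set of labeled sites. By McDiarmid's inequality, (i) fails for given $B$ and $\Phi$ with probability at most $2\exp(-2n^{22})$.

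For a given graph, the number in (ii) has mean at most $Nn^{1/4}(\#\cL/n)^2\leq Nn^{-3/2}/2$. Changing the status of one site changes it by at most $n^{1/4}+1\leq2n^{1/4}$. So (ii) fails for this graph with probability at most $\exp(-Nn^{-7/2}/8)\leq\exp(-n^{21})$. A union bound finishes the proof.
\end{proof}

\subsection{The spaces $X_n$ and $Y_n$.}

Fix $A$ and $(\Phi_s)_{s\in A}$ as in Lemma \ref{random}. Let $X_n=E^n$ and $Y_n=G^S\times E^n$, with the norms given by the modulars
\begin{align*}
\fm_{X_n}(x)&=\sum_{s\in A}M(|x_s|)+n^{-2}|x|^4,\\
\fm_{Y_n}(y,x)&=\sum_{s\in A}\Phi_s(y_s)+\|y\|_Z^4+n^{-2}|x|^4.
\end{align*}
Thus $X_n$ is a subspace of a modular sum of Euclidean spaces, and $Y_n$ is a subspace of a modular sum of Euclidean spaces and of $Z=(G^S,\|\cdot\|_Z)$. All the functions involved belong to $\cO_q$. Define $f_n:X_n\to Y_n$ by $f_n(x)=(\phi(x),x)$.

Since $M(t)=O(t^q)$, Lemma \ref{frame}(ii) gives
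\begin{equation}\label{Xnorm}
\|x\|_{X_n}\leq O(1)\Big(\sum_{s\in A}|x_s|^q\Big)^{1/q}+n^{-1/2}|x|=O(|x|).
\end{equation}
If $s\in A$ and $|u|=1$, then $\fm_{X_n}(s\otimes u)\geq M(1)=1$, while $\fm_{X_n}(s\otimes u/2)\leq1/4+O(Nn^{-q/3})+n^{-2}\leq1$. So
\begin{equation}\label{spike}
|u|\leq\|s\otimes u\|_{X_n}\leq2|u|,\quad\text{for }s\in A,\ u\in E.
\end{equation}
Let $\|\cdot\|_A$ be the norm on $G^A$ with modular $\sum_{s\in A}\Phi_s(y_s)$. We have $\Phi(y)=O(|y|^q)$ on $G$, and \eqref{growth} gives $|y|^q=O(\Phi(y))$ when $\Phi(y)\leq1$. Hence $\|y\|_A$ and $(\sum_{s\in A}|y_s|^q)^{1/q}$ agree up to factors $O(1)$.

The last lemma of this section will show that the other summands of our final space cannot help to embed $X_n$. Call a Banach space \emph{$(r,T)$-admissible} if it is finitely representable in some $W\oplus V$, where $W$ is a modular sum of Euclidean spaces with functions in $\cO_r$, and $T(V)\leq T$. From now on, $\gamma$ is a standard Gaussian vector in $E^n$.

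\begin{lemma}\label{cotype}
Let $U$ be $(r,T)$-admissible, let $F=F(\gamma)$ be a $U$-valued random vector in $L_r$, and let $e\in E$ be a unit vector. Then
$$\frac1{\#A}\sum_{t\in A}\big\|\Ex\langle\gamma,t\otimes e\rangle F\big\|=O\big((\#A)^{-1/r}\big)\,(\Ex\|F\|^r)^{1/r}.$$
\end{lemma}

\begin{proof}
By the density of simple functions, we may assume that $F$ has finite dimensional range. It then suffices to treat the cases $U=W$ and $U=V$. Assume $\Ex\|F\|^r=1$, and let $Pw=\Ex\langle\gamma,w\otimes e\rangle F$, for $w\in\R^n$.

Let $U=W$, with functions $\Theta_b$ and modular $\fm$, and denote components by $F_b$ and $P_b$. Put $v_b=(\Ex|F_b|^2)^{1/2}$ and $\lambda=(\#A)^{1/r}/2$. By Bessel's inequality, $\|P_b\|_\HS\leq v_b$. By \eqref{growth}, $\Theta_b(a)\leq\Theta_b(v)(1+(a/v)^r)$ for $a\geq0$ and $v>0$. Using Lemma \ref{frame}(ii), and then the convexity of $\tau\mapsto\Theta_b(\tau^{1/2})$, we get
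$$\frac1{\#A}\sum_{t\in A}\Theta_b(\lambda|P_bt|)\leq2\Theta_b(v_b)\leq2\,\Ex\Theta_b(|F_b|).$$
Sum over $b$. By \eqref{modnorm}, the average of $\fm(\lambda Pt)$ is at most $2\,\Ex(1+\|F\|^r)=4$. As $\|y\|\leq1+\fm(y)$, the average of $\|Pt\|$ is at most $5/\lambda$.

Let $U=V$. Take $I\subset A$ with $\#I=\kappa$, and unit functionals $v_t^*$ which norm the vectors $Pt$. The variables $\langle\gamma,t\otimes e\rangle$, $t\in I$, have covariance matrix of norm at most $2$. So adding an independent centered Gaussian vector to them produces variables $\sqrt2\gamma_t$, with the $\gamma_t$ independent and standard. By the inequalities of H\"older and Jensen,
$$\sum_{t\in I}\|Pt\|\leq\|F\|_{L_4}\Big\|\sum_{t\in I}\langle\gamma,t\otimes e\rangle v_t^*\Big\|_{L_{4/3}}\leq\sqrt2\,\Big\|\sum_{t\in I}\gamma_tv_t^*\Big\|_{L_{4/3}}\leq\sqrt2\,T\kappa^{3/4}.$$
Averaging over $I$ bounds the average of $\|Pt\|$ by $\sqrt2\,T\kappa^{-1/4}=O(n^{-1/12})$. This suffices, since $(\#A)^{-1/r}\geq n^{-1/40}$.
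\end{proof}

\section{Coarse maps between the random spaces.}\label{secrigid}

We keep the notation of Section \ref{secrandom}. The purpose of this section is to prove the following.

\begin{theorem}\label{rigid}
For all sufficiently large $n$, the following holds. Let $U$ be an $(r,T)$-admissible space, and let $g:X_n\to Y_n\oplus U$ be a map with $\|g(x)-g(x')\|\leq\|x-x'\|+1$ for all $x,x'$. Then there is a map $\mu:K\to G$ such that
\begin{equation}\label{goal}
\rho_g(|u-v|)-250\leq\|\mu(u)-\mu(v)\|_\Phi\leq2|u-v|+250,
\end{equation}
for all $u,v\in K$ and all $\Phi\in\cL$.
\end{theorem}

We will show that, for most $s\in A$, a move in the directions $s\otimes E$ is seen only by the $s$-th coordinate of $g$, and that this coordinate is essentially a function of $x_s$. These functions can then be recovered from $n$ values of $g$, which carry too little information to depend on the labels.

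\begin{proof}
None of the bounds $O(\cdot)$ and $o(\cdot)$ below depends on $g$ or $U$. For $y=(y',x,w)\in G^S\times E^n\times U$, write $y_s$ for $y'_s$, and put
\begin{align*}
\|y\|_\out&=\max\{\|y'\|_Z,\ n^{-1/2}|x|,\ \|w\|\},\\
[y]_t&=\|(y_s1_{s\neq t})_{s\in A}\|_A+2\|y\|_\out,\quad\text{for }t\in A.
\end{align*}
Then $\|y\|_\out\leq\|y\|$, and
\begin{equation}\label{split}
\|y_t\|_{\Phi_t}\leq\|y\|\leq\|y_t\|_{\Phi_t}+[y]_t\quad\text{and}\quad[y]_t\leq3\|y\|.
\end{equation}

We begin by smoothing $g$. By Theorem 1.4 of \cite{Br}, a map $g$ from a metric space into a normed space is, for every $\delta>0$, within uniform distance $\inf_{\tau>0}\omega_g(\tau)+\delta$ of a continuous map. So there is a continuous $g_0$ within distance $2$ of $g$, and $\omega_{g_0}(\tau)\leq\tau+5$. Define $\eta$ by $\eta^{-q}=\Ex\|\gamma\|_{X_n}^q$. By \eqref{Xnorm},
$$\eta^{-1}=O\big((\#A)^{1/q}\big)=O(n^{1/40}).$$
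The map $x\mapsto\Ex g_0(x+\eta\gamma)$ is continuously differentiable, and it is within distance $8$ of $g$. \emph{We replace $g$ by this map}, translated so that $g(0)=0$. This lowers $\rho_g$ by at most $16$. We now have
\begin{equation}\label{cl}
\|g(x)-g(x')\|\leq\|x-x'\|+5,
\end{equation}
and the directional derivatives of $g$ are given by
$$\partial_hg(x)=\eta^{-1}\Ex\langle\gamma,h\rangle F_x,\quad\text{where }F_x=g_0(x+\eta\gamma)-g_0(x).$$
Since $(\Ex\|F_x\|^q)^{1/q}\leq6$, we obtain
\begin{equation}\label{crude}
\|\partial_hg(x)\|=O(n^{1/40})|h|.
\end{equation}

\medskip\noindent\textbf{Step 1:} Uniformly in $x\in E^n$ and in the unit vector $e\in E$,
$$\frac1{\#A}\sum_{t\in A}\|\partial_{t\otimes e}g(x)\|_\out=o(1).$$

The spaces $Z$, $E^n$ and $U$ are $(r,T)$-admissible. Applying Lemma \ref{cotype} to the three corresponding components of $F_x$, we bound the left side by $O((\#A)^{1/q-1/r})$. This is $o(1)$ because $r<q$.

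\medskip\noindent\textbf{Step 2:} Uniformly in $x\in E^n$ and in the unit vector $e\in E$,
\begin{equation}\label{columns}
\frac1{\#A}\sum_{t\in A}\Big(\sum_{s\in A\setminus\{t\}}|\partial_{t\otimes e}g_s(x)|^q\Big)^{1/q}=O(n^{-1/40}).
\end{equation}

For $s\in S$, define $D_s:\R^n\to G$ by $D_sw=\partial_{w\otimes e}g_s(x)$. By \eqref{crude}, $\|(D_sw)_{s\in S}\|_Z\leq n$ for each vector $w$ of the standard basis of $\R^n$. Approximate these $n$ vectors by $y^1,\ldots,y^n\in\cN$, as in Lemma \ref{Z}(ii). We obtain operators $P_s$ and a graph in $\mathfrak D$, with
$$\sum_{s\in S}\|D_s-P_s\|_\HS^2\leq Nn^{-3}.$$
Call $s\in A$ \emph{bad} if $\|D_s-P_s\|_\HS>n^{-1/20}$. There are at most $Nn^{-2}$ bad sites. As $\dim G=O(1)$, \eqref{crude} gives $\|D_s\|_\HS=O(n^{1/40})$, so $\|D_s\|_\HS\leq n^{1/20}-1$, for every $s\in A$.

Call $t\in A$ \emph{exceptional} if $|D_st|>2n^{-1/20}$ for some $s\in A\setminus\{t\}$. If this $s$ is not bad, then $s\to t$ in our graph. By Lemma \ref{frame}(i), each bad $s$ accounts for at most $n^{1/4}$ exceptional sites. So, by Lemma \ref{random}(ii), the number of exceptional sites is at most $2Nn^{-3/2}=O(n^{-1/2}\#A)$. The term of index $t$ in \eqref{columns} is $O(n^{1/40})$ for every $t$, by \eqref{crude}. If $t$ is not exceptional, it is at most $2n^{-1/20}N^{1/q}\leq2n^{-1/40}$. This proves \eqref{columns}.\medskip

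For the remaining steps, let $s$ be uniformly distributed on $A$, let $x$ and $z$ be standard Gaussian vectors in $E^n$, and let the three be independent. An event is \emph{likely} if it has probability $1-o(1)$. For $u\in E$, let
$$x^{s,u}=x+s\otimes(u-x_s).$$
This is the orthogonal projection of $x$ onto the affine subspace $\{h\mid h_s=u\}$. The vector $x_s$ is a standard Gaussian vector in $E$, and it is independent of $(s,x^{s,0},z)$. In particular, for $u\in K\cup\{0\}$, the probability that $x_s\in u+Q$ is a positive number which does not depend on $n$.

\medskip\noindent\textbf{Step 3:} For each $u\in K$, it is likely that $\|g_s(x^{s,u})-g_s(z^{s,u})\|_{\Phi_s}\leq86$.\medskip

Let $\sigma=1/\log n$ and $\tilde g=\mathcal P_\sigma g$. Since $\partial_h\tilde g=\sqrt{1-\sigma^2}\,\mathcal P_\sigma\partial_hg$, estimates \eqref{crude} and \eqref{columns} hold for $\tilde g$ as well. We first improve \eqref{crude} in the directions $h=t\otimes e$, where $t\in A$ and $|e|=1$. Fix $x_0\in E^n$, and put $\zeta=\langle\gamma,h\rangle$ and $w=\sqrt{1-\sigma^2}\,x_0+\sigma(\gamma-\zeta h)$. Then $\zeta$ and $w$ are independent, and Gaussian integration by parts gives
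$$\partial_h\tilde g(x_0)=\sigma^{-1}\sqrt{1-\sigma^2}\ \Ex\,\zeta\big(g(w+\sigma\zeta h)-g(w)\big).$$
By \eqref{spike} and \eqref{cl}, this has norm $O(1/\sigma)$. So every term in the average \eqref{columns} for $\tilde g$ is $O(1/\sigma)$. Consequently, uniformly in $x_0$ and $e$,
\begin{equation}\label{rows}
\frac1{\#A}\sum_{\substack{t,t'\in A\\ t\neq t'}}|\partial_{t\otimes e}\tilde g_{t'}(x_0)|^q=O(\sigma^{1-q}n^{-1/40})=o(1).
\end{equation}

Now condition on $s$. Let $e_1,\ldots,e_d$ be the standard basis of $E$, and put
$$\eps_s=\Ex_x\Big(\sum_{t\in A\setminus\{s\}}\sum_{k=1}^d|\partial_{t\otimes e_k}\tilde g_s(x)|^q\Big)^{1/q}.$$
By \eqref{rows} and Jensen's inequality, the average of $\eps_s$ over $A$ is $o(1)$.

Let $\ell$ be a functional of norm at most $1$ on $(G,\|\cdot\|_{\Phi_s})$. By \eqref{split} and \eqref{cl}, the function
$$F(h)=\inf_{h'\in X_n}\{\ell(g_s(h'))+\|h-h'\|_{X_n}\}$$
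is within $5$ of $\ell\circ g_s$, and it is $1$-Lipschitz on $X_n$. So $F_1=\mathcal P_\sigma F$ is $1$-Lipschitz on $X_n$, and it is within $5$ of $F_2=\ell\circ\tilde g_s$.

Let $v=\nabla F_2(x)$. Then $|v|=O(n^{1/40})$ and $\langle v_t,e_k\rangle=\ell(\partial_{t\otimes e_k}\tilde g_s(x))$. The gradient of $F_2$ along $H_s=\{h\mid h_s=0\}$ is $v^{s,0}$, and $(v^{s,0})_t=v_t-\langle s,t\rangle v_s$, which vanishes for $t=s$. By \eqref{Xnorm},
$$\Ex_x\|v^{s,0}\|_{X_n}=O(\eps_s)+O\big((n^{-1/3}N^{1/q}+n^{-1/2})\,n^{1/40}\big)=O(\eps_s)+o(1).$$

Put $x'=z^{s,x_s}$. This is again a standard Gaussian vector in $E^n$. Given $x_s$, the vectors $x-s\otimes x_s$ and $x'-s\otimes x_s$ are independent standard Gaussian vectors in $H_s$. Apply Lemma \ref{conc} to the functions $h\mapsto F_i(s\otimes x_s+h)$ on $H_s$, and integrate over $x_s$. We get
$$\Pb(|F_1(x)-F_1(x')|>24\mid s)=O(\eps_s)+o(1).$$
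By \eqref{Xnorm}, $|\nabla F|=O(1)$. So, by \eqref{hermite}, $|F-F_1|\leq1$ at both $x$ and $x'$, outside an event of probability $O(\sigma^2)$. Altogether, $|\ell(g_s(x)-g_s(x'))|\leq36$, outside an event of conditional probability $O(\eps_s)+o(1)$.

Let $\ell$ run through a set of $O(1)$ functionals which norm $(G,\|\cdot\|_{\Phi_s})$ up to a factor $2$, and average over $s$. We conclude that $\|g_s(x)-g_s(x')\|_{\Phi_s}\leq72$ is likely. This remains true conditionally on the event $x_s\in u+Q$. On that event, $x-x^{s,u}=x'-z^{s,u}=s\otimes(x_s-u)$ has norm at most $2$, so \eqref{cl} gives
$$\|g_s(x^{s,u})-g_s(z^{s,u})\|_{\Phi_s}\leq72+14.$$
The conditioning does not change the law of $(s,x^{s,u},z^{s,u})$, and Step 3 follows.

\medskip\noindent\textbf{Step 4:} For all $u,v\in K$, it is likely that
\begin{equation}\label{onsite}
\rho_g(|u-v|)-43\leq\|g_s(x^{s,u})-g_s(x^{s,v})\|_{\Phi_s}\leq2|u-v|+5.
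\end{equation}

We may assume that $u\neq v$. Let $e=(u-v)/|u-v|$. By Steps 1 and 2, $\Ex[\partial_{s\otimes e}g(x)]_s=o(1)$. Let $w$ lie on the segment from $v$ to $u$. Given $s$, the law of $x+s\otimes w$ has density $\exp(\langle h_s,w\rangle-|w|^2/2)$ at the point $h$, with respect to the law of $x$. This density is $O(1)$ where $h_s\in w+Q$. Therefore
$$\Ex\,1_{\{x_s\in Q\}}[\partial_{s\otimes e}g(x+s\otimes w)]_s=o(1),$$
uniformly in $w$. Integrating along the segment, we see that, conditionally on $x_s\in Q$, it is likely that $[g(x+s\otimes u)-g(x+s\otimes v)]_s\leq1$. If $x_s\in Q$, then $x+s\otimes u$ and $x+s\otimes v$ are within distance $2$ of $x^{s,u}$ and $x^{s,v}$, respectively. So \eqref{split} and \eqref{cl} give
$$[g(x^{s,u})-g(x^{s,v})]_s\leq1+2\cdot3\cdot7=43.$$
As before, the conditioning does not change the law of $(s,x^{s,u},x^{s,v})$, so this inequality is likely. Since $x^{s,u}-x^{s,v}=s\otimes(u-v)$, inequality \eqref{onsite} now follows from \eqref{spike}, \eqref{split} and \eqref{cl}.

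\medskip\noindent\textbf{Step 5:} Removing the dependence on the labels.\medskip

Let $z^1,\ldots,z^n$ be further independent standard Gaussian vectors in $E^n$, and define $i(s,u)$ by \eqref{index}. As $\Ex\|z^i\|_{X_n}^q=O(N)$, Markov's inequality and \eqref{cl} show that it is likely that
\begin{equation}\label{bounded}
\|g(z^i)\|\leq n,\quad\text{for all }i\leq n.
\end{equation}
Let $u\in K$. It is also likely that $z_s^{i(s,u)}\in u+Q$, in which case $z^{i(s,u)}$ is within distance $2$ of $(z^{i(s,u)})^{s,u}$. The index $i(s,u)$ depends only on $z^1_s,\ldots,z^n_s$. So $(s,x,(z^{i(s,u)})^{s,u})$ has the same law as $(s,x,z^{s,u})$. By Step 3 and \eqref{cl}, it is likely that
\begin{equation}\label{sample}
\|g_s(z^{i(s,u)})-g_s(x^{s,u})\|_{\Phi_s}\leq93.
\end{equation}

By Fubini's theorem, we can fix $x,z^1,\ldots,z^n$ so that \eqref{bounded} holds, and so that, for all but $o(\#A)$ sites $s\in A$, \eqref{onsite} and \eqref{sample} hold for all $u,v\in K$. By Lemma \ref{Z}(ii), there are $y^1,\ldots,y^n\in\cN$ with
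$$\sum_{s\in S}\sum_{i=1}^n|y^i_s-g_s(z^i)|^2\leq Nn^{-3}.$$
Thus, for all but $O(Nn^{-3})$ sites $s\in A$, we have $\|y^i_s-g_s(z^i)\|_{\Phi_s}\leq1$ for every $i$. For \emph{every} $s\in S$, define $\mu_s:K\to G$ by
$$\mu_s(u)=y_s^{i(s,u)}.$$
For all but $o(\#A)=o(N/n)$ sites $s\in A$, we have $\|\mu_s(u)-g_s(x^{s,u})\|_{\Phi_s}\leq94$ for all $u\in K$, and \eqref{onsite} holds. Since $43+2\cdot94+16\leq250$, at each of these sites $\mu_s$ satisfies \eqref{goal}, with the original $\rho_g$, for the single label $\Phi=\Phi_s$.

Now fix $u,v\in K$ and $\Phi\in\cL$. Let $B$ be the set of all $s\in S$ such that $\mu_s$ violates \eqref{goal} for this choice of $u$, $v$ and $\Phi$. The vectors $(\mu_s(u))_{s\in S}$ and $(\mu_s(v))_{s\in S}$ belong to $\mathfrak Y$, so $B\in\mathfrak B$. We have just seen that
$$\#\{s\in B\cap A\mid\Phi_s=\Phi\}=o(N/n).$$
By Lemma \ref{random}(i), $\#B=o(N)$. There are only $O(1)$ triples $(u,v,\Phi)$. So, for large $n$, some site $s$ belongs to none of the sets $B$, and $\mu=\mu_s$ is as required.
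\end{proof}

\section{A uniform embedding with no coarse counterpart.}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
For $j\geq1$, let $q_j=1000+1/j$, and let $R_j\to\infty$ be integers to which Proposition \ref{model} applies. That proposition gives a $q_j$-model $(E_j,G_j,M_j,\cL_j,\varphi_j)$ and a finite set $K_j\subset E_j$, for $R=R_j$.

We define finite dimensional spaces $X^j$ and $Y^j$ by induction. Let $Y^{<j}$ be the product of $Y^1,\ldots,Y^{j-1}$, normed by the sum of their modulars. Apply Sections \ref{secrandom} and \ref{secrigid} to the $j$-th model, with
$$K=K_j,\qquad r=q_{j+1},\qquad T=T_j=T(Y^{<j})+1.$$
Choose $n$ large enough for all the conclusions of those sections to hold. Denote the resulting objects $X_n$, $Y_n$, $Z$ and $f_n$ by $X^j$, $Y^j$, $Z^j$ and $f^j$.

Let $X$ be the space of all $x=(x^j)_j\in\prod_jX^j$ for which the modular $\fm_X(x)=\sum_j\fm_{X^j}(x^j)$ is finite, with the associated norm. Define $Y$ and $\fm_Y$ in the same way. Each of $X$ and $Y$ is a closed subspace of a modular sum of finite dimensional spaces which satisfy \eqref{clarkson}, with functions in $\cO_{1001}$. So $X$ and $Y$ are separable, and they are uniformly convex by Lemma \ref{uc}.

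(i) Let $f(x)=(f^j(x^j)-f^j(0))_j$. Apply Proposition \ref{model}(i) at each labeled site, and Lemma \ref{Z}(i) for each $j$. The constants are absolute, and $\sum_i\min\{1,a_i\}\geq\min\{1,\sum_ia_i\}$ for $a_i\geq0$. Hence, for all $x,x'\in X$,
$$\min\{1,\fm_X(x-x')\}\lesssim\fm_Y(f(x)-f(x'))\lesssim\fm_X(x-x').$$
Taking $x'=0$ shows that $f$ maps $X$ into $Y$. By \eqref{modnorm}, $f$ is a uniform embedding.

(ii) It suffices to show that there is no coarse embedding $g$ of $X$ into an ultrapower $Y^\cU$. Suppose that there is one. Multiplying $g$ by a constant, we may assume that $\omega_g(1)\leq1$. Dividing segments into pieces of length at most $1$, we get $\|g(x)-g(x')\|\leq\|x-x'\|+1$.

Fix $j$. Let $W_j$ be the modular sum of all the Euclidean spaces which occur in the modulars of the spaces $Y^k$, $k>j$. Their functions belong to $\cO_{q_{j+1}}$. Let
$$V_j=Y^{<j}\oplus\Big(\bigoplus_{k>j}Z^k\Big)_{\ell_4}.$$
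The $\ell_4$-sum satisfies \eqref{clarkson}, so $T(V_j)\leq T_j$. Splitting $\fm_Y$ into four parts gives a linear map $J:Y\to Y^j\oplus W_j\oplus V_j$ with $\|y\|/4\leq\|Jy\|\leq\|y\|$. As $Y^j$ is finite dimensional, $J$ induces a linear map
$$J^\cU:Y^\cU\to Y^j\oplus(W_j\oplus V_j)^\cU$$
with the same bounds. The space $(W_j\oplus V_j)^\cU$ is $(q_{j+1},T_j)$-admissible. So Theorem \ref{rigid} applies to the restriction of $J^\cU\circ g$ to $X^j$. It gives a map $\mu:K_j\to G_j$ such that
$$\tfrac14\rho_g(|u-v|)-250\leq\|\mu(u)-\mu(v)\|_\Phi\leq2|u-v|+250,$$
for all $u,v\in K_j$ and $\Phi\in\cL_j$. The function $\rho_g/4$ is nondecreasing and unbounded, and it does not depend on $j$. For large $j$, this contradicts Proposition \ref{model}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{locfin}]
Let $(x_i)_i$ be a dense sequence in $X$. Choose $w_k\in X$ with $\|w_k+x_i\|\geq k$ for all $i\leq k$. The set $\Lambda=\{w_k+x_i\mid i\leq k\}$ is locally finite. Suppose that $h:\Lambda\to Y$ is a coarse embedding, and let $\cU$ be a free ultrafilter on the positive integers. Then
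$$x_i\mapsto\big(h(w_k+x_i)-h(w_k+x_1)\big)_{k\geq i}$$
is a coarse embedding of $\{x_i\}_i$ into $Y^\cU$. Composing it with a map which sends each point of $X$ to some $x_i$ within distance $1$, we contradict Theorem \ref{main}(ii).
\end{proof}

Our argument does not address the other implication in Problem \ref{prob}. It also uses that each site of $Y_n$ carries only one copy of $G$. Since Rosendal's theorem provides a coarse embedding as soon as infinitely many copies of the target are available, we close with the intermediate case.

\begin{problem}
If a separable Banach space $X$ uniformly embeds into a Banach space $Y$, must $X$ coarsely embed into a finite power of $Y$?
\end{problem}

\end{document}
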